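\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\CC}{{\mathbb C}}
\nc{\ZZ}{{\mathbb Z}}
\nc{\QQ}{{\mathbb Q}}
\nc{\Gm}{{\mathbb G}_m}
\nc{\Fq}{{\mathbb F}_q}
\nc{\Ql}{\overline{\mathbb Q}_\ell}
\nc{\Bun}{\on{Bun}}
\nc{\Aut}{\on{Aut}}
\nc{\Sym}{\on{Sym}}
\nc{\Hit}{\on{Hit}}
\nc{\Nilp}{\on{Nilp}}
\nc{\Op}{\on{Op}}
\nc{\Mon}{\on{Mon}}
\nc{\Rirr}{R^{\on{irr}}}
\nc{\F}{{\mathcal F}}
\nc{\M}{{\mathcal M}}
\nc{\N}{{\mathcal N}}
\nc{\D}{{\mathcal D}}
\nc{\K}{{\mathcal K}}
\nc{\X}{{\mathcal X}}
\nc{\cS}{{\mathcal S}}
\nc{\cL}{{\mathcal L}}
\nc{\cO}{{\mathcal O}}
\nc{\g}{{\mathfrak g}}
\nc{\z}{{\mathfrak z}}
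\nc{\q}{{\mathfrak q}}
\nc{\cG}{{\check G}}
\nc{\cg}{{\check{\mathfrak g}}}

\title{On the monodromy of Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

\ssec{}

Let $X$ be a smooth projective curve of genus $g\geq 2$, and let $E$ be an
irreducible local system of rank $n$ on it. Gaitsgory's vanishing theorem
\cite{Ga}, combined with \cite{FGV}, produces a Hecke eigensheaf $\Aut_E$ on
$\Bun_n$. In characteristic $0$, the proof of the geometric Langlands conjecture
\cite{GLC} gives an eigensheaf $\F_\sigma$ on $\Bun_G$ for every reductive $G$
and every irreducible $\cG$-local system $\sigma$.

These theorems do not say which sheaves one has obtained. On a dense open subset,
$\F_\sigma$ is a local system of very large rank $N$; for $GL_n$,
$$N=\prod_{i=2}^n i^{(2i-1)(g-1)}.$$
In this paper we determine its monodromy group.

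We show that this group is as large as Verdier duality permits. Let $G$ be simple,
and let $X$ be a generic curve of large genus. Then for {\it every} Zariski dense
$\sigma$, the monodromy group of $\F_\sigma$ on the neutral component of $\Bun_G$
is, up to scalars and finite index, $Sp_N$ or $SO_N$ if the Weyl group contains
$-1$, and $SL_N$ otherwise. For an arbitrary curve of genus $\geq 2$, the same
holds on a dense open set of $\sigma$. For $GL_n$ we also treat positive
characteristic.

\ssec{}

Over a finite field, the monodromy of $\Aut_E$ governs the values of the
corresponding cusp form. Berry's random wave conjecture \cite{Be}, studied for
Maass forms in \cite{HR}, predicts that such values are Gaussian. We prove an
analog of this prediction for $PGL_n$ over function fields, for every $n$, in the
limit of a large constant field. No averaging over the spectrum is involved. On
a general curve of large genus, {\it each} unramified cusp form with full geometric
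Galois group has Gaussian moments of all orders below $N$, up to an error
$O(q^{-1/2})$ which is uniform in the curve and in the form.

\ssec{}

The proof has four steps.

\medskip

First, we consider the component of the global nilpotent cone on which the Higgs
field is everywhere regular. It has multiplicity one, and we prove that it is
conormal to a {\it divisor} in $\Bun_G$. The monodromy of $\F_\sigma$ around this
divisor is therefore a pseudo-reflection.

\medskip

Secondly, a group containing a pseudo-reflection is classical, unless it becomes
reducible on a subgroup of bounded index. We exclude the latter possibility for a
generic oper, by degenerating the quantum Hitchin system to the classical one.
Hence the exceptional $\sigma$ lie in a proper closed subset.

\medskip

Thirdly, when $X$ is generic, the exceptional set is stable under the mapping class
group. In large genus the orbit of any Zariski dense $\sigma$ is Zariski dense,
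so there are no exceptions.

\medskip

Finally, the formula for $\Aut_E$ supplied by the vanishing theorem makes sense over
$\ZZ[1/\ell]$. It shows that $\Aut_E$ is lisse on an open set which does not depend
on $E$, and this allows us to pass to positive characteristic.

\ssec{Earlier work}

The singular support of $\Aut_E$ was predicted by Laumon \cite{La1}. The facts about
$\F_\sigma$ that we need are due to Beilinson--Drinfeld \cite{BD},
F{\ae}rgeman--Raskin \cite{FR} and Gaitsgory--Raskin \cite{GR1}. For rank $2$ and
genus $2$, the local systems and their local monodromy are described in \cite{DPS};
the fundamental groups of some very stable loci are studied in \cite{BM}.

The link between the everywhere regular component and the Whittaker coefficient is
due to \cite{FR} and \cite{NT}. In rank $2$ our divisor is a theta divisor, and
appears in \cite{PP}. The complement of the very stable locus has pure codimension
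one by \cite{FK}, but this does not determine the image of a given component of the
nilpotent cone.

The use of pseudo-reflections, and the passage from monodromy to equidistribution,
follow Deligne and Katz, cf. \cite{De2}, \cite{Ka}, \cite{KS}. Differential Galois
groups of quantum integrable systems were considered in \cite{BEG}. The study of
orbit closures by means of Dehn twists goes back to Goldman \cite{Go} and
Previte--Xia \cite{PX}, see also \cite{GT}. Our version relies on the theorem of
Landesman--Litt \cite{LL} on finite orbits.

\ssec{What is not proved}

We treat only the neutral component of $\Bun_G$, and we do not decide between $Sp_N$
and $SO_N$. For special curves, or in small genus, we do not exclude exceptional
Zariski dense $\sigma$. The open set of curves to which the arithmetic results apply
is not explicit, and it may omit finitely many characteristics. We say nothing about
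fixed $q$ and growing genus.

\ssec{}

Sect.~\ref{statements} contains the precise statements. In Sect.~\ref{strategy} the
main theorem is reduced to three assertions, which are proved in
Sects.~\ref{divisor}, \ref{quasiclassical} and \ref{mcg}. Sect.~\ref{charp} deals
with positive characteristic, and Sect.~\ref{values} with cusp forms.

\ssec{Conventions}

Throughout, $G$ is a simple group of adjoint type, so that $\cG$ is simply connected.
We write $\Omega$ for the canonical bundle of $X$, and fix a square root $\theta$
of it. In Sects.~\ref{strategy}--\ref{mcg} the ground field is $\CC$.

For a local system $V$, we denote by $\Mon(V)$ the derived group of the identity
component of the Zariski closure of its monodromy. This group does not change if we
twist $V$ by a local system of rank one, or restrict it to a dense open subset of a
smooth variety. We will usually suppress cohomological shifts and Tate twists.
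A {\it pseudo-reflection} is an invertible operator $t$ with $\on{rk}(t-1)=1$.

\section{The statements} \label{statements}

\ssec{}

Let $2=d_1<d_2\leq\dots\leq d_r$ be the degrees of the basic invariant polynomials on
$\g$. We say that $G$ is {\it of real type} if all the $d_i$ are even. Equivalently,
the Weyl group contains $-1$, or the Chevalley involution is inner. The group $PGL_n$
is of real type only for $n=2$.

Let $\Bun_G^0$ be the neutral component of $\Bun_G$. Consider the Hitchin map
$$h:T^*\Bun_G^0\to \Hit:=\bigoplus_i H^0(X,\Omega^{d_i}).$$
Its scheme-theoretic zero fiber $\Nilp$ is Lagrangian. A bundle is {\it very stable}
if it has no non-zero nilpotent Higgs field. Fix a dense open $U\subset\Bun^0_G$
which is a variety and consists of very stable bundles. The map
$T^*U\to U\times\Hit$ is finite and flat, of degree
$$N=\prod_i d_i^{(2d_i-1)(g-1)}\geq 8.$$

Let $R=\on{Hom}(\pi_1(X),\cG)$. This variety is irreducible by \cite{Li}, and the
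open subset $\Rirr$ of irreducible homomorphisms is smooth. We call $\sigma\in R$
{\it dense} if its image is Zariski dense in $\cG$.

\ssec{} \label{known}

By \cite{GLC}, Betti sheaves on $\Bun_G$ with nilpotent singular support are equivalent
to ind-coherent sheaves with nilpotent singular support on the stack of Betti
$\cG$-local systems. For $\sigma\in\Rirr$, let $\F_\sigma$ correspond to the skyscraper
at $\sigma$. We will use the following facts, for which see \cite[Sect.~6]{GR1} and
\cite{FR}.

\smallskip

\noindent (E1) Every Hecke eigensheaf with eigenvalue $\sigma$ is a direct sum of shifts
of $\F_\sigma$. The same holds for D-modules, where $\F_\sigma$ is regular holonomic and
matches the Betti object under the Riemann--Hilbert correspondence. This is true for
any reductive group.

\smallskip

\noindent (E2) $\F_\sigma$ is perverse, and its characteristic cycle over $\Bun^0_G$ is
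the cycle $[\Nilp]$.

\smallskip

\noindent (E3) If $\sigma$ is dense, then $\F_\sigma|_{\Bun^0_G}$ is irreducible.

\smallskip

By (E2), the restriction of $\F_\sigma$ to $U$ is a local system of rank $N$. We denote
it by $V_\sigma$.

\begin{defn}
A local system $V$ of rank $N$ has maximal monodromy (relative to $G$) if
$\Mon(V)$ is $Sp_N$ or $SO_N$ when $G$ is of real type, and $SL_N$ when it is not.
\end{defn}

We call a complex curve {\it generic} if it lies over the generic point of
$\M_{g,\QQ}$. Here is the main result.

\begin{thm} \label{main}
\hfill

\noindent{\em (1)} For any complex curve $X$ of genus $\geq 2$, the dense $\sigma$ for
which $V_\sigma$ has maximal monodromy form a non-empty Zariski open subset of $R$.

\smallskip

\noindent{\em (2)} There is an integer $g_0(G)\geq 3$ such that if $X$ is generic of
genus $g\geq g_0(G)$, then $V_\sigma$ has maximal monodromy for every dense $\sigma$.
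\end{thm}

\ssec{}

Now take $G=PGL_n$. Fix $g\geq g_0(G)$ and a prime $\ell$.

\begin{thm} \label{main p}
There is a non-empty open subscheme $S\subset\M_{g,\ZZ[1/\ell]}$ with the following
property. Let $k$ be an algebraically closed field, let $X\in S(k)$, and let $E$ be a
$\Ql$-local system of rank $n$ on $X$ with $\Mon(E)=SL_n$. Then on every component of
$\Bun_n$ of degree divisible by $n$, the sheaf $\Aut_E$ is generically a local system of
rank $N$ with maximal monodromy.
\end{thm}

Note that $S$ contains a dense open set of curves in all but finitely many
characteristics. Some condition on $E$ is necessary: if $E$ is self-dual, then so is
$\Aut_E$.

\ssec{} \label{forms}

Fix an isomorphism $\Ql\simeq\CC$. Let $X\in S(\Fq)$, and let $f$ be a non-zero cuspidal
Hecke eigenfunction on $\Bun_{PGL_n}(\Fq)$. By \cite{Laf}, it corresponds to a local
system $E$ on $X$ of rank $n$ with trivial determinant. We say that $f$ has
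{\it full Galois group} if the geometric monodromy of $E$ is Zariski dense in $SL_n$.
When $n=2$ the Hecke eigenvalues are real, and we take $f$ to be real-valued.

Let $\mu$ be the standard complex Gaussian measure if $n\geq 3$, and the standard real
one if $n=2$. In both cases $\int|z|^2d\mu=1$.

\begin{thm} \label{waves}
One can choose $S$, constants $C$ and $q_0$, and a fiberwise dense open subscheme $U$ of
the relative stack $\Bun^0_{PGL_n}$ over $S$, so that the following holds.

Let $q\geq q_0$, let $X\in S(\Fq)$, and let $f$ have full Galois group. Then $f$ can be
scaled so that $|f|^2$ has mean $1$ on $U_X(\Fq)$, and for all $a,b\geq 0$ with $a+b<N$,
$$\Bigl|\frac{1}{|U_X(\Fq)|}\sum_{\M\in U_X(\Fq)} f(\M)^a\,\overline{f(\M)}{}^{\,b}
-\int z^a\bar z^b\,d\mu\Bigr|\leq C\,q^{-1/2}.$$
\end{thm}

\begin{cor} \label{gaussian}
Fix $n$. There is a function $q_1(g)$ with the following property. Let $(X_j,f_j)$ be a
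sequence as in Theorem~\ref{waves}, with $g_j\to\infty$ and $q_j\geq q_1(g_j)$. Choose
$\M\in\Bun^0_{PGL_n}({\mathbb F}_{q_j})$ at random, with probability proportional to
$1/|\Aut(\M)|$. Then $f_j(\M)$ converges in distribution to $\mu$.
\end{cor}

\section{Strategy of the proof} \label{strategy}

Here we state three theorems, to be proved in the next three sections, and deduce
Theorem~\ref{main} from them.

\ssec{}

The first one concerns only the geometry of the nilpotent cone.

\begin{thm} \label{Kostant}
There is an irreducible component $\Lambda$ of $\Nilp$ such that $h$ is smooth at the
generic point of $\Lambda$, and the closure $\Delta$ of the image of $\Lambda$ in
$\Bun^0_G$ is a divisor.
\end{thm}

We call $\Delta$ the {\it Kostant divisor}. Put $\Gamma=\pi_1(U)$, and let $t\in\Gamma$
be a small loop around a general point of $\Delta$.

\begin{cor} \label{reflection}
If $\sigma$ is dense, then $t$ acts on $V_\sigma$ as a pseudo-reflection.
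\end{cor}

\begin{proof}
By (E2) and (E3), $\F_\sigma|_{\Bun^0_G}$ is the intermediate extension of $V_\sigma$.
Hence the conormal variety of $\Delta$ occurs in its characteristic cycle with
multiplicity $\on{rk}(t-1)$. This conormal variety is the conic Lagrangian $\Lambda$,
which has multiplicity one in $[\Nilp]$.
\end{proof}

The second theorem provides one good eigenvalue, and the third allows us to move
eigenvalues around.

\begin{thm} \label{opers}
Let $\Gamma_1,\dots,\Gamma_k\subset\Gamma$ be subgroups of finite index containing $t$.
There exists $\sigma\in\Rirr$ such that:

\smallskip

\noindent{\em (1)} $V_\sigma$ is irreducible under each $\Gamma_i$.

\smallskip

\noindent{\em (2)} If $G$ is not of real type, $V_\sigma\otimes V_\sigma$ has no
$\Gamma$-stable line.
\end{thm}

\begin{thm} \label{orbits}
There is an integer $g_0(G)\geq 3$ such that for $g\geq g_0(G)$ and any dense
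$\sigma\in R$, the translates of $\sigma$ under the mapping class group and conjugation by
$\cG$ are Zariski dense in $R$.
\end{thm}

\ssec{}

The deduction uses three lemmas.

\begin{lem} \label{groups}
For $N\geq 3$ there is a constant $c(N)$ with the following property. Let a group
$\Gamma$ act on $V=\CC^N$, with $t\in\Gamma$ acting as a pseudo-reflection. Suppose that
$V$ is irreducible under every subgroup of index $\leq c(N)$ that contains $t$. Then
$\Mon(V)$ is $SL_N$, $Sp_N$ or $SO_N$.
\end{lem}

\begin{proof}
By Jordan's theorem, every finite subgroup of $GL_N(\CC)$ has a normal abelian subgroup
of index at most some $J(N)$. Put $c(N)=\max(N,J(N))$.

Suppose that $\Gamma$ permutes the summands of a non-trivial decomposition
$V=\oplus V_i$. If $t$ stabilized none of them, its fixed space would have dimension
$\leq N/2<N-1$. So the stabilizer of some $V_i$ contains $t$, and it has index $\leq N$.
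This contradicts the hypothesis. Thus $V$ is primitive.

Let $H$ be the Zariski closure of the image of $\Gamma$. By primitivity, $V$ is isotypic
under $H^0$. So $V=A\otimes B$, where $A$ is an irreducible $H^0$-module, $H^0$ acts
trivially on $B$, and every element of $H$ has the form $a\otimes b$.

Write $t=a\otimes b$. If $b$ is not a scalar, choose $v\in B$ which is not an eigenvector
of $b$. Then $A\otimes v$ contains no non-zero vector fixed by $t$, so $\dim A=1$.
Likewise, if $a$ is not a scalar, then $\dim B=1$. Since $t$ is not a scalar, one of these
cases occurs.

Suppose that $\dim A=1$. Then, modulo scalars, $H$ coincides with a finite subgroup of
$SL_N$. Its normal abelian subgroups are scalar, by primitivity. So the image of $\Gamma$
in $PGL_N$ has order $\leq J(N)$. The preimage in $\Gamma$ of the cyclic subgroup generated
by $t$ then contradicts the hypothesis.

Hence $\dim B=1$, and the semisimple Lie algebra of $\Mon(V)$ acts irreducibly. By
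\cite[Theorem 1.4]{Ka}, an irreducible semisimple subalgebra of $\mathfrak{gl}_N$ which is
normalized by a pseudo-reflection is $\mathfrak{sl}_N$, $\mathfrak{sp}_N$ or
$\mathfrak{so}_N$.
\end{proof}

\begin{lem} \label{family}
There is an algebraic vector bundle on $\Rirr$, with an action of $\Gamma$, whose fiber at
$\sigma$ is the representation $V_\sigma$.
\end{lem}

\begin{proof}
On Betti sheaves with nilpotent singular support, the functor of stalk at the base point of
$U$ is co-represented by a compact object ${\mathcal P}$, cf. \cite[Sect.~3]{GR1}. All these
sheaves are locally constant on $U$, so $\Gamma$ acts on the functor, and hence on
${\mathcal P}$.

The Langlands equivalence takes ${\mathcal P}$ to a coherent complex. Its pull-back to the
smooth variety $\Rirr$ is perfect, and the derived fiber at $\sigma$ of the dual complex is
$\on{RHom}({\mathcal P},\F_\sigma)=V_\sigma$. Each of these fibers lives in one degree.
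Therefore the dual complex is a vector bundle, up to a shift.
\end{proof}

\begin{lem} \label{transport}
Let $X$ be generic of genus $\geq 3$, let $\sigma$ be dense, and let $m$ be a mapping class.
Then $V_\sigma$ has maximal monodromy if and only if $V_{\sigma\circ m}$ does.
\end{lem}

\begin{proof}
The matrix entries of $\sigma$ lie in a finitely generated ring. So we can identify the
field of coefficients with some $\Ql$ in such a way that $\sigma$ becomes an \'etale local
system. Then so does $\sigma\circ m$.

By the $\ell$-adic Langlands equivalence in characteristic $0$, cf. \cite[Sect.~2]{GR2}, there
is a non-zero \'etale eigensheaf with eigenvalue $\sigma$. By (E1), the Betti sheaf attached
to any such eigensheaf is a sum of shifts of $\F_\sigma$. The Zariski closure of monodromy is
the same in the \'etale and Betti senses. Thus maximality is a property of the pair
$(X,\sigma)$ that can be expressed in \'etale terms, and so it is preserved by automorphisms
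of the ground field $\CC$.

The curve $X$ is obtained from the universal curve over $K=\overline\QQ(\M_g)$ by an
embedding $K\subset\CC$. The group $\Aut(\CC/K)$ acts on $X$. It surjects onto
$\pi_1(\M_{g,\overline\QQ})$, which is the profinite completion of the mapping class group,
compatibly with the outer actions on the \'etale fundamental group of $X$. Hence some element
of $\Aut(\CC/K)$ carries $(X,\sigma)$ to $(X,\sigma\circ m)$.
\end{proof}

\ssec{Proof of Theorem \ref{main}}

Since $\Gamma$ is finitely generated, it has finitely many subgroups
$\Gamma_1,\dots,\Gamma_k$ of index $\leq c(N)$ that contain $t$. Let $Z\subset\Rirr$ be the
set of $\sigma$ for which (1) or (2) of Theorem~\ref{opers} fails. It is closed, by
Lemma~\ref{family} and the properness of Grassmannians. By Theorem~\ref{opers}, $Z\neq\Rirr$.

We claim that a dense $\sigma$ has maximal monodromy if and only if $\sigma\notin Z$.

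The ``only if'' direction is clear, because $\Mon(V_\sigma)$ is contained in the closure of
every subgroup of finite index. Conversely, let $\sigma\notin Z$. By
Corollary~\ref{reflection} and Lemma~\ref{groups}, $\Mon(V_\sigma)$ is $SL_N$, $Sp_N$ or
$SO_N$. In the last two cases its invariants in $V_\sigma\otimes V_\sigma$ form a
$\Gamma$-stable line, so these cases are excluded unless $G$ is of real type. The Verdier dual
of $\F_\sigma$ is an eigensheaf for the twist of $\sigma$ by the Chevalley involution. So if
$G$ is of real type, then $V_\sigma$ is self-dual by (E1), and $SL_N$ is excluded. This proves
the claim.

\medskip

Dense homomorphisms exist, since $\pi_1(X)$ surjects onto a free group of rank $2$. They form
an open subset of $R$, by Lemma~\ref{criterion} below. As $R$ is irreducible, we obtain (1).

For (2), suppose that some dense $\sigma$ lies in $Z$. By Lemma~\ref{transport}, so does its
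entire orbit. This contradicts Theorem~\ref{orbits}. \qed

\section{The Kostant divisor} \label{divisor}

In this section we prove Theorem~\ref{Kostant}.

\ssec{}

We will compute the differential of the projection $\Nilp\to\Bun_G^0$ at one point, induced
from the principal $SL_2$. The next proposition supplies this point.

\begin{prop} \label{rank two}
For any integer $m_0$ there is an $SL_2$-bundle $\N$ on $X$ such that:

\smallskip

\noindent{\em (1)} $H^0(\N\otimes\theta)$ is spanned by one nowhere vanishing section.

\smallskip

\noindent{\em (2)} $H^0(\Sym^{2m-1}(\N)\otimes\theta)=0$ for $2\leq m\leq m_0$.
\end{prop}

\begin{proof}
Let $\Theta=\{L: H^0(L\otimes\theta)\neq 0\}\subset\on{Pic}^0(X)$. It is an irreducible
symmetric divisor, and it is not preserved by any non-zero translation.

For $j\geq 2$, multiplication by $j$ does not map $\Theta$ into itself. Indeed, otherwise
$[j]^*\Theta$ would contain the $j^{2g}$ distinct translates of $\Theta$ by $j$-torsion points,
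whereas it is numerically equivalent to $j^2\Theta$.

Thus, for a general $L\in\Theta$, we have $H^\bullet(L^j\otimes\theta)=0$ for
$2\leq |j|\leq 2m_0$. Moreover, $H^0(L\otimes\theta)$ and $H^0(L^{-1}\otimes\theta)$ are
one-dimensional; let $u$ and $v$ be their generators. The product $uv$ is a general section of
$\Omega$, so it has simple zeros. In particular, $u$ and $v$ have no common zero.

\medskip

Consider a versal deformation $\N$ of the $SL_2$-bundle $L\oplus L^{-1}$. Its base is smooth,
with tangent space
$$H^1(\cO)\oplus H^1(L^2)\oplus H^1(L^{-2}).$$
Serre duality with $uv$, $v^2$ and $u^2$ gives non-zero linear forms $x$, $y$ and $z$ on the
three summands, respectively.

At the origin, the bundle $\Sym^{2m-1}(\N)\otimes\theta$ is the sum of the $L^j\otimes\theta$
over odd $j$ with $|j|\leq 2m-1$. Only the terms with $j=\pm1$ have cohomology. Hence, near the
origin, the cohomology of this bundle is computed by a $2\times 2$ matrix $A_m$ that vanishes
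at the origin. The linear part of $A_m$ is the cup product with the Kodaira--Spencer class.

Let $e,f\in\mathfrak{sl}_2$ be the standard nilpotent generators. In the representation
$\Sym^{2m-1}$, the operator $ef$ acts on the weight $1$ line by $m^2$. So, after scaling the
weight vectors, and in the bases given by $u$ and $v$,
$$A_m=\begin{pmatrix} x & my\\ mz & -x\end{pmatrix}+\dots,\qquad
\det(A_m)=-(x^2+m^2yz)+\dots$$

Take a tangent vector with $(x,y,z)=(1,1,-1)$. It is a smooth point of the cone $x^2+yz=0$. By
the implicit function theorem, there is an analytic arc with this tangent vector along which
$\det(A_1)$ vanishes. Let $\N$ be a point of the arc which is close to the origin, but distinct
from it.

For $m\geq 2$, the leading coefficient of $\det(A_m)$ along the arc is $m^2-1\neq 0$. This
gives (2). The matrix $A_1$ has rank one, and its kernel tends to the line spanned by the
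section $(u,-v)$ of $(L\oplus L^{-1})\otimes\theta$. This section vanishes nowhere, which
gives (1).
\end{proof}

\ssec{Proof of Theorem \ref{Kostant}}

Put $m_i=d_i-1$. Under the principal homomorphism $SL_2\to G$ we have
$\g=\oplus_i\Sym^{2m_i}$. Since $G$ is simple, $m_1=1$ and $m_i\geq 2$ for $i>1$.

Take $\N$ as in Proposition~\ref{rank two} with $m_0=m_r$, and let $s$ span
$H^0(\N\otimes\theta)$. Let $\M\in\Bun_G^0$ be the induced $G$-bundle, and put
$$\phi=s^2\in H^0(\Sym^2(\N)\otimes\Omega)\subset H^0(\g_\M\otimes\Omega).$$
This Higgs field is regular nilpotent at every point of $X$. Its centralizer
$\z_\phi\subset\g_\M$ is the sum of the line sub-bundles spanned by the $s^{2m_i}$. Contraction
with $s$ therefore gives an isomorphism
\begin{equation} \label{quotient}
\g_\M/\z_\phi\simeq\bigoplus_i\Sym^{2m_i-1}(\N)\otimes\theta.
\end{equation}

The map $\g^{\on{reg}}/G\to\g/\!/G$ is a smooth gerbe, banded by the centralizer. Hence the
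deformations of $(\M,\phi)$ relative to $\Hit$ are governed by $H^\bullet(X,\z_\phi)$. As $H^2$
vanishes, $h$ is smooth at $(\M,\phi)$. So this point lies on a unique component $\Lambda$ of
$\Nilp$, which is smooth there, with tangent space $H^1(\z_\phi)$.

The differential of $\Lambda\to\Bun_G^0$ is the map $H^1(\z_\phi)\to H^1(\g_\M)$. Its cokernel
is $H^1(\g_\M/\z_\phi)$. Each summand in \eqref{quotient} has Euler characteristic $0$, so by
Proposition~\ref{rank two} this cokernel is one-dimensional. Thus the image of $\Lambda$ has
codimension at most $1$. It is not dense, because a general point of $\Lambda$ is a non-zero
nilpotent Higgs field, while a general bundle is very stable. \qed

\section{The quasi-classical argument} \label{quasiclassical}

In this section we prove Theorem~\ref{opers}.

\ssec{}

Let $Y\to U$ be the connected finite \'etale cover attached to a subgroup of $\Gamma$ that
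contains $t$. Put $\kappa=\CC(\Hit)$. We begin with the classical counterpart of the theorem.

\begin{lem} \label{connected}
The field $\kappa$ is algebraically closed in $\CC(T^*Y)$.
\end{lem}

\begin{proof}
Let $\Hit'$ be the normalization of $\Hit$ in the algebraic closure of $\kappa$ in
$\CC(T^*Y)$. Its coordinate ring is the integral closure of $\cO(\Hit)$ in $\cO(T^*Y)$. This is
a non-negatively graded domain with $\CC$ in degree $0$. Hence $\Hit'$ has a single point $0'$
over $0\in\Hit$.

The bundles with infinite automorphism group have codimension $\geq 2$ in $\Bun_G$, cf.
\cite[Sect.~2.10]{BD}. Since $t$ fixes a sheet of $Y$, we can therefore enlarge $Y$ to a
connected Deligne--Mumford stack $Y^+$, \'etale over $\Bun^0_G$, whose image contains the generic
point of $\Delta$. The stack $T^*Y^+$ is smooth and irreducible, so its Hitchin map factors
through $\Hit'$.

By Theorem~\ref{Kostant}, this Hitchin map is smooth at some point over $0$. It follows that
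the homomorphism
$$\widehat\cO_{\Hit,0}\to\widehat\cO_{\Hit',0'}$$
has a left inverse. Its target is a normal domain, finite over the source. So the homomorphism
is bijective, and $\Hit'\to\Hit$ has degree one.
\end{proof}

\ssec{}

We recall the construction of \cite{BD}. Let $\Op$ be the affine space of $\cg$-opers on $X$.
The algebra $\cO(\Op)$ is filtered, with associated graded $\cO(\Hit)$. It maps to the algebra
of differential operators on a square root of the canonical bundle of $\Bun^0_G$, and the
induced map on symbols is $h^*$.

For $\chi\in\Op$, let $\D_\chi$ be the quotient of the sheaf of differential operators by the
left ideal generated by the maximal ideal of $\chi$. It is the restriction to $\Bun_G^0$ of a
Hecke eigensheaf, whose eigenvalue is the irreducible local system $\sigma_\chi$ underlying
$\chi$. On $U$ it is a vector bundle of rank $N$ with connection. By (E1), it has regular
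singularities, and its monodromy representation is $V_{\sigma_\chi}$.

Let $\D_\eta$ be the geometric generic member of this family. We regard it as a vector space
with connection over the function field of $Y$, with constants extended to an algebraic closure
of $\CC(\Op)$.

\begin{prop} \label{generic oper}
The connection $\D_\eta$ is irreducible. If $\D_\eta\otimes\D_\eta$ contains a sub-connection of
rank one, then $G$ is of real type.
\end{prop}

\begin{proof}
Replace $Y$ by an affine open subset on which the square root of the canonical bundle is trivial.
Form the Rees algebras $\cO(\Op)_\hbar$ and $\D(Y)_\hbar$. The second is a finite projective
module of rank $N$ over $\cO(Y)\otimes\cO(\Op)_\hbar$, because this is so modulo $\hbar$. Here
$\cO(Y)$ acts on the left and $\cO(\Op)_\hbar$ on the right.

The fraction field $K=\CC(\Op)(\hbar)$ of $\cO(\Op)_\hbar$ carries the $\hbar$-adic valuation,
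with residue field $\kappa$. A given sub-connection of $\D_\eta$, or of its tensor square, is
defined over a finite extension $K'$ of $K$. Extend the valuation to $K'$, and let $\kappa'$ be
the residue field. We obtain a discrete valuation on $K'(Y)$, with residue field $\kappa'(Y)$.

The Rees algebra defines a lattice in our connection over $K'(Y)$. This lattice is stable under
$\hbar\xi$ for every vector field $\xi$ on $Y$. Its reduction is the $\kappa'(Y)$-algebra
$$A=\CC(T^*Y)\underset{\kappa}\otimes\kappa',$$
on which $\hbar\xi$ acts as multiplication by the symbol of $\xi$. These symbols generate $A$.
By Lemma~\ref{connected}, $A$ is a field.

Intersecting a sub-connection of $\D_\eta$ with the lattice and reducing, we obtain an ideal of
$A$ of the same dimension. This proves the first assertion.

\medskip

Over an algebraic closure of $\kappa'(Y)$, the spectrum of $A$ consists of $N$ covectors
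$\psi_1,\dots,\psi_N$. They form a generic fiber of $T^*Y\to Y\times\Hit$, and the Galois group of
$\kappa'(Y)$ permutes them transitively.

A sub-connection of rank one in the tensor square reduces to a line in
$A\otimes_{\kappa'(Y)}A$ which is stable under all the operators $\xi\otimes1+1\otimes\xi$. Its
eigenvalue is a covector $\alpha$, rational over $\kappa'(Y)$, and $\alpha=\psi_i+\psi_j$ for
some $i,j$. By transitivity, the set $\{\psi_i\}$ is stable under $\psi\mapsto\alpha-\psi$. Hence
$$N\alpha=2\sum_i\psi_i.$$

The sum on the right is the trace of the tautological covector along the finite flat map
$T^*Y\to Y\times\Hit$. It is therefore a polynomial of weight $1$ on $\Hit$. All coordinates on
$\Hit$ have weight $\geq 2$, so the sum vanishes, and $\alpha=0$. Thus $h(-\psi)=h(\psi)$ for a
generic covector $\psi$. This forces all the $d_i$ to be even.
\end{proof}

\ssec{Proof of Theorem \ref{opers}}

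Choose a countable algebraically closed field $k_0\subset\CC$ over which $X$, $U$ and the covers
$Y_i$ attached to the $\Gamma_i$ are defined. Let $\chi\in\Op(\CC)$ be generic over $k_0$.

By the Nullstellensatz, the existence of a sub-connection of a given rank is unaffected by an
extension of algebraically closed fields of constants. Both $\D_\eta$ and $\D_\chi$ are obtained
by such extensions from the member of the family over the algebraic closure of $k_0(\Op)$. So
Proposition~\ref{generic oper}, applied to each $Y_i$ and to $U$, holds for $\D_\chi$.

As $\D_\chi$ has regular singularities, its algebraic sub-connections correspond to
sub-representations of the monodromy, and likewise for its tensor square. We can therefore take
$\sigma=\sigma_\chi$. \qed

\section{The mapping class group argument} \label{mcg}

In this section we prove Theorem~\ref{orbits}. The main point is that, in large genus, a dense
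representation is already dense on simple closed curves.

\ssec{}

Let $H=\cG(\CC[\epsilon]/\epsilon^2)=\cg\rtimes\cG$ be the tangent group of $\cG$. A homomorphism
$\pi_1(X)\to H$ is a pair $(\rho,\xi)$, where $\rho\in R$ and $\xi$ is a $1$-cocycle with values
in $\cg_\rho$.

A proper closed subgroup of $H$ that surjects onto $\cG$ meets the irreducible module $\cg$
trivially. It is therefore a Levi subgroup, and is conjugate to $\cG$. Hence $(\rho,\xi)$ has
Zariski dense image whenever $\rho$ is dense and $\xi$ is not a coboundary.

\begin{lem} \label{criterion}
Each of the groups $\cG$ and $H$ has a finite-dimensional representation $P$ such that a subgroup
is Zariski dense if and only if it spans the same subalgebra of $\on{End}(P)$ as the whole group.
\end{lem}

\begin{proof}
By Jordan's theorem, the irreducible representations of finite subgroups of $\cG$ have bounded
dimension. Let $P'$ be an irreducible representation of $\cG$ of larger dimension. A proper closed
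subgroup of $\cG$ is reducible on $P'$ if it is finite, and on $\cg$ if it is not. So
$P=\cg\oplus P'$ works for $\cG$.

For $H$, take $P\otimes\CC[\epsilon]/\epsilon^2$. A closed subgroup that spans the same algebra as
$H$ surjects onto $\cG$. It cannot be a Levi subgroup, since the algebra spanned by $H$ is not
semisimple.
\end{proof}

\ssec{Frames}

Remove an open disk from $X$, and let $F$ be the fundamental group of the resulting surface, based
on the boundary. A {\it frame} is a basis $(a_1,b_1,\dots,a_g,b_g)$ of $F$ such that
$\prod[a_i,b_i]$ is the boundary loop, where $[a,b]=aba^{-1}b^{-1}$. By the Dehn--Nielsen theorem,
all frames are obtained from the standard one by diffeomorphisms that fix the boundary.

We call the pairs $(a_i,b_i)$ {\it handles}. A {\it block} is a non-empty string of consecutive
handles in a frame, and its genus is the number of these handles. To {\it reframe} a block is to
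replace it by another basis of the subgroup it generates, with the same product of commutators.
We will use three such moves.

\smallskip

\noindent (i) Interchange two adjacent blocks, keeping either one of them unchanged. The other gets
conjugated by the product of commutators of the first, or by its inverse.

\smallskip

\noindent (ii) Replace a handle $(x,y)$ by $(x,yx)$.

\smallskip

\noindent (iii) For adjacent handles $(x,y),(a,b)$, put $w=y^{-1}a$, and replace them by
$$(xw,\,w^{-1}yw),\quad (w^{-1}aw,\,bw).$$
Both products of commutators are equal to $xyx^{-1}\,w\,ba^{-1}b^{-1}$. Note that
$w^{-1}yw=a^{-1}ya$.

\smallskip

Fix a finite-dimensional representation of $F$. For a block $B$, let $A(B)$ be the algebra spanned
by the image of the subgroup that $B$ generates. We use the same letter for an element of $F$ and
for its image.

\begin{lem} \label{splitting}
For every $\delta$ there is an integer $c_\delta$ with the following property. Any block $B$ of genus
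$>c_\delta$ with $\dim A(B)\leq\delta$ can be reframed as $B_1B_2$, where $B_1$ has genus
$\leq c_\delta$ and $A(B_1)=A(B_2)=A(B)$.
\end{lem}

\begin{proof}
We use induction on $\delta$, the case $\delta=1$ being trivial. Below, ``bounded'' means bounded in
terms of $\delta$, and the genus of $B$ is assumed large in terms of $\delta$.

The algebra $A=A(B)$ is generated by at most $\delta$ of the handles. Moving these to the front by
(i), we obtain $B=B_1B_2$ with $B_1$ of bounded genus and $A(B_1)=A$. Put $A'=A(B_2)$, and suppose that
$A'\neq A$. We will enlarge $A'$, while keeping $A(B_1)=A$ and increasing the genus of $B_1$ by a
bounded amount. At most $\delta$ such steps will prove the lemma.

By the induction hypothesis, applied twice, we can reframe $B_2$ as $T_1T_2T_3$, where $T_1$ and $T_2$
have bounded genus and $A(T_i)=A'$ for all $i$. Using (i) and (ii), we can arrange that the last handle
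$(x,y)$ of $B_1$ has $y\notin A'$. Let $(a,b)$ be the first handle of $T_1$, so that $a,b\in A'$.

Apply (iii) to these two handles, and denote the resulting blocks by $B_1^*$ and $T_1^*$. Then
interchange $T_1^*$ and $T_2$, keeping $T_2$ unchanged. We obtain
$$B=(B_1^*\,T_2)\,(T_1^{**}\,T_3),$$
where $T_1^{**}$ is a conjugate of $T_1^*$ by an element whose image lies in $A'$.

The algebra $A(B_1^*T_2)$ contains $a$, $a^{-1}ya$ and $xy^{-1}a$, as well as the remaining handles of
$B_1$. So it equals $A$. The algebra $A(T_1^{**}T_3)$ contains $A'$, and therefore also $A(T_1^*)$. In
particular it contains $by^{-1}a$, and hence $y$. So it is strictly larger than $A'$.
\end{proof}

\begin{prop} \label{simple curves}
There is an integer $g_0(G)$ such that for $g\geq g_0(G)$ and any homomorphism $\pi_1(X)\to H$ with
Zariski dense image, the images of the elements represented by simple closed curves are Zariski dense
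in $H$.
\end{prop}

\begin{proof}
Put $e=\dim H$. By Lemmas~\ref{criterion} and \ref{splitting}, when $g$ is large there is a frame which
consists of blocks $T_1,\dots,T_{e(e+1)}$, each of which has dense image in $H$. By grouping blocks, we
can also assume that each has genus $\geq e^2$.

Thicken the base point to an oriented interval $I$ of the boundary. Our surface is the boundary
connected sum of subsurfaces corresponding to the $T_i$, which meet $I$ in consecutive subintervals.
Consider the embedded arcs in the $i$-th subsurface, with both ends on $I$, which begin to the left of
where they end. Let $\Sigma_i\subset H$ consist of $1$ and of the images of these arcs.

Arcs of this kind in successive subsurfaces can be joined along $I$ into one embedded arc. So every
element of $\Sigma_1\Sigma_2\cdots\Sigma_j$ is the image of a simple closed curve.

In any frame of $T_i$, each generator or its inverse is represented by an arc as above. This has two
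consequences. First, $\Sigma_i$ generates a dense subgroup of $H$. Secondly, the image of $\Sigma_i$ in
$\cG$ is infinite. Indeed, otherwise the representation of the $i$-th subsurface group on $\cg$ would have
a finite orbit under the mapping class group. By \cite[Theorem 1.2.1]{LL}, a representation of the
fundamental group of a punctured surface of genus $g'$, with finite orbit and of rank $<\sqrt{g'+1}$, has
finite image. This contradicts density.

\medskip

Suppose that $P\neq H$ is an irreducible closed subset of the closure of $\Sigma_1\cdots\Sigma_j$. We will
find one of larger dimension in the closure of $\Sigma_1\cdots\Sigma_{j+e+1}$. Starting from $P=\{1\}$ and
$j=0$, this proves the proposition in at most $e$ steps.

Let $Q$ be an irreducible component of the closure of $\Sigma_{j+e+1}$ whose image in $\cG$ is not a point.
Let $\q$ be the Lie algebra of the connected group generated by $QQ^{-1}$. It is not contained in the
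abelian ideal $\cg$, which is the only non-zero proper ideal of $\on{Lie}(H)$.

Put $\q_0=\q$, and let $\q_s$ be the span of $\on{Ad}(\Sigma_{j+e+1-s})\q_{s-1}$. Then
$\q_s\supset\q_{s-1}$. In the case of equality, $\q_{s-1}$ is an ideal, and so equals $\on{Lie}(H)$. Hence
$\q_e=\on{Lie}(H)$.

The stabilizer $H_P=\{k\in H: Pk=P\}$ is a proper closed subgroup. So there exists
$x\in\Sigma_{j+1}\cdots\Sigma_{j+e}$ with $\on{Ad}(x)\q\not\subset\on{Lie}(H_P)$. The closure of $PxQ$ is
irreducible. If its dimension were that of $P$, the set $Pxq$ would be independent of $q\in Q$, and we
would have $xQQ^{-1}x^{-1}\subset H_P$. This contradicts the choice of $x$.
\end{proof}

\ssec{Proof of Theorem \ref{orbits}}

Let $O\subset R$ be the closure of the set of translates of $\sigma$, and let $O_0$ be an irreducible
component of $O$. It is stable under conjugation, and its general point is dense.

For $\gamma\in\pi_1(X)$ represented by a simple closed curve, let $C(\gamma)\subset\cG$ be the closure of
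$\{\rho(\gamma):\rho\in O_0\}$. The mapping class group permutes the finitely many components of $O$, and
it has finitely many orbits on simple closed curves. So only finitely many subsets occur as $C(\gamma)$. Let
$C\subsetneq\cG$ be the union of those which are different from $\cG$.

Let $\rho$ be a very general point of $O_0$. We can assume that $\rho$ is dense, and that it is a smooth
point of $O$. We can also assume that whenever $C(\gamma)=\cG$, the element $\rho(\gamma)$ generates a
Zariski dense subgroup of a maximal torus $T_\gamma$. Indeed, this excludes only countably many proper closed
subsets of $O_0$.

Recall the following from \cite{Go}. Cutting $X$ along $\gamma$ and regluing by $z\in T_\gamma$ gives an
algebraic family $\rho_z\in R$. For $z=\rho(\gamma)^k$, this is the effect of the $k$-th power of the Dehn
twist. The derivative of the family in a direction $w\in\on{Lie}(T_\gamma)$ is a class in $H^1(X,\cg_\rho)$,
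whose Poincar\'e pairing with a class $\xi$ is $\pm(w,\xi(\gamma))$. Here $(\ ,\ )$ is the Killing form.

Since $O$ is closed and stable under Dehn twists, it contains the whole family $\rho_z$. So these derivatives
are tangent to $O_0$ at $\rho$.

\medskip

Suppose that $O_0\neq R$. Then the image of $T_\rho O_0$ in $H^1(X,\cg_\rho)$ is a proper subspace. Choose a
non-zero class $\xi$ orthogonal to it. By the above,
\begin{equation} \label{orthogonal}
\xi(\gamma)\perp\on{Lie}(T_\gamma)\quad\text{whenever } C(\gamma)=\cG.
\end{equation}

The homomorphism $(\rho,\xi)$ has dense image in $H$. Consider the set of elements $(v,k)\in\cg\rtimes\cG$
such that $k$ is regular semisimple, $k\notin C$, and $v$ is not orthogonal to the centralizer of $k$ in
$\cg$. This set is open and non-empty. By Proposition~\ref{simple curves}, it contains
$(\xi(\gamma),\rho(\gamma))$ for some simple closed curve $\gamma$. Since $\rho(\gamma)\notin C$, we have
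$C(\gamma)=\cG$. This contradicts \eqref{orthogonal}. \qed

\medskip

The proof of Theorem~\ref{main} is now complete.

\section{Passage to positive characteristic} \label{charp}

In this section $G=PGL_n$, and we prove Theorem~\ref{main p}.

\ssec{}

We recall the first construction of \cite[Sect.~3]{FGV}. Fix a multiple $d$ of $n$, large in terms of $n$ and
$g$. Let $\Bun'_n$ classify pairs $(\M,s)$, where $\M$ is a vector bundle of rank $n$ and degree
$d+n(n-1)(g-1)$, and $s:\Omega^{n-1}\to\M$ is non-zero.

Let $\widetilde{\mathcal Q}$ classify bundles $\M$ as above, together with a flag of subsheaves
$$0=\M_0\subset\M_1\subset\dots\subset\M_n\subset\M$$
and isomorphisms $s_i:\Omega^{n-i}\simeq\M_i/\M_{i-1}$. There are three maps out of $\widetilde{\mathcal Q}$.
The map $\nu$ to $\Bun'_n$ remembers $(\M,s_1)$. The map $\alpha$ to the stack of torsion sheaves of length $d$
remembers $\M/\M_n$. The map $\on{ev}$ to ${\mathbb A}^1$ is the sum of the classes of the extensions
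$\M_{i+1}/\M_{i-1}$. Put
$$\cS'_E=\nu_!\bigl(\alpha^*(\cL_E)\otimes\on{ev}^*({\mathcal I}_\psi)\bigr),$$
where $\cL_E$ is Laumon's sheaf and ${\mathcal I}_\psi$ is the Artin--Schreier sheaf.

By \cite{FGV} and \cite{Ga}, if $E$ is irreducible of rank $n$, then $\cS'_E$ is the pull-back of $\Aut_E$ over
the locus where $\M$ is stable. The same holds for D-modules in characteristic $0$.

\ssec{}

Let us put this formula over a base. The group $\Gm$ acts freely on $\widetilde{\mathcal Q}$ by
$s_i\mapsto c^{i-1}s_i$. This action preserves $\nu$ and $\alpha$, and scales $\on{ev}$ by $c^{\pm1}$. By
\cite{La2}, the $!$-direct image of ${\mathcal I}_\psi$ to ${\mathbb A}^1/\Gm$ is, up to a shift, $\Psi=Rj_*\Ql$,
where $j$ is the inclusion of the open point. Thus
\begin{equation} \label{homogeneous}
\cS'_E=\nu_!\bigl(\alpha^*(\cL_E)\otimes\on{ev}^*(\Psi)\bigr),
\end{equation}
where the three maps now have source $\widetilde{\mathcal Q}/\Gm$.

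The complex $\Psi$ is defined over $\ZZ[1/\ell]$. The sheaf $\cL_E$ is obtained by taking the direct image of
$E^{\boxtimes d}$ from the stack of torsion sheaves with a full flag, and then the invariants of the Springer action
of the symmetric group, cf. \cite[Sect.~1]{Ga}. This also makes sense in families, because locally in the smooth
topology the map that forgets the flag is a base change of the Grothendieck--Springer map for $\mathfrak{gl}_d$ over
$\ZZ[1/\ell]$.

Let $S$ be a non-empty open subscheme of $\M_{g,\ZZ[1/\ell]}$, and let $\X\to S$ be the universal curve. For any
$T\to S$ and any local system $E$ on $\X_T$, formula \eqref{homogeneous} defines a complex on the relative stack
$\Bun'_{n,T}$. Its formation commutes with base change.

\begin{prop} \label{uniform}
After shrinking $S$, there are open subschemes $B\subset\Bun'_{n,S}$ and $U\subset\Bun^0_{PGL_n,S}$, surjective over
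$S$ and involving only stable bundles, such that:

\smallskip

\noindent{\em (1)} For all $T$ and $E$, the cohomology sheaves of $\cS'_E$ are lisse on $B_T$.

\smallskip

\noindent{\em (2)} $B$ maps smoothly onto $U$, with geometrically irreducible fibers.

\smallskip

\noindent{\em (3)} $B$ is the complement of a relative normal crossings divisor in a smooth projective $S$-scheme.
\end{prop}

\begin{proof}
Start with a non-empty affine open $B$ on which $\M$ is stable, and whose image in $\Bun^0_{PGL_n,S}$ is a scheme.
Consider the stack which classifies a point of $\widetilde{\mathcal Q}/\Gm$ over $B$ together with a full flag in
$\M/\M_n$. It is representable and of finite type over $B\times_S\X^d$. Let $\K$ be the $!$-direct image of
$\on{ev}^*(\Psi)$ from this stack to $B\times_S\X^d$.

The complex $\K$ is constructible, and it does not depend on $E$. By the projection formula, $\cS'_E|_{B_T}$ is a direct
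summand of
$$\on{pr}_*(\K\otimes E^{\boxtimes d}),\qquad \on{pr}:B_T\times_T\X_T^d\to B_T.$$

By generic local acyclicity \cite[Th\'eor\`eme 2.13]{De1}, we can shrink $B$ so that $\K$ becomes universally locally
acyclic over it. This property survives base change and tensoring with a local system. Since $\on{pr}$ is proper, we
obtain (1).

Let $U$ be the image of $B$. A geometric fiber of $B\to U$ is an open subset of a projective bundle over an abelian
variety, which gives (2). Finally, (3) holds over the generic point of $S$ by resolution of singularities, and so it
holds after shrinking $S$.
\end{proof}

\ssec{Proof of Theorem \ref{main p}} \label{specialization}

Take $S$ as in Proposition~\ref{uniform}. Twisting $E$ by a local system of rank one has the same kind of effect on
$\Aut_E$, so we can assume that $\det(E)$ is trivial. By the Hecke property, it suffices to consider the component of
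$\Bun_n$ fixed above.

Let $T$ be the strict henselization of $S$ at the geometric point $X$. Since $\X_T\to T$ is proper, $E$ extends to a local
system on $\X_T$. Choose a point $\eta:\on{Spec}(\CC)\to T$ over the generic point. The complex curve $\X_\eta$ is generic.
The specialization map $\pi_1(\X_\eta)\to\pi_1(X)$ is surjective, so $E$ defines a dense $SL_n$-local system $\sigma$ on
$\X_\eta$.

By the D-module version of \cite{FGV} and \cite{Ga}, and the Riemann--Hilbert correspondence applied to
\eqref{homogeneous}, the restriction of $\cS'_E$ to $B_\eta$ is the pull-back of an eigensheaf on $\Bun_n$, which is
irreducible on each component. The pull-back of $\F_\sigma$ to $\Bun_n$ is an eigensheaf with the same eigenvalue. By the
uniqueness of eigensheaves for $GL_n$, the two agree on our component.\footnote{The Hecke property in the form used in
\cite{FGV} suffices for this. By \cite[Sect.~14]{AGKRRV}, it implies that the sheaf has nilpotent singular support and is
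spectrally supported at the irreducible local system $\sigma$. The corresponding block is generated by the eigensheaf of
Sect.~\ref{known}.}
Hence $\cS'_E|_{B_\eta}$ is the pull-back of $V_\sigma$.

It follows that $\cS'_E|_{B_T}$ is a single local system $V$ of rank $N$. By Theorem~\ref{main}(2) and
Proposition~\ref{uniform}(2), its restriction to $B_\eta$ has maximal monodromy.

The generic point of $T$ has characteristic $0$. So, by Proposition~\ref{uniform}(3) and Abhyankar's lemma, every local system
on $B_T$ is tame along the boundary. By the specialization theorem for tame fundamental groups \cite[Exp.~XIII]{SGA1}, the
restrictions of $V$ to $B_\eta$ and to $B_X$ have the same monodromy group. The second restriction is the pull-back of
$\Aut_E$ along a smooth dominant map with irreducible fibers, and the theorem follows. \qed

\section{Values of cusp forms} \label{values}

\ssec{Proof of Theorem \ref{waves}}

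Take $S$, $B$ and $U$ as in Proposition~\ref{uniform}. All implied constants below depend only on these data. Let $X$, $f$ and
$E$ be as in Sect.~\ref{forms}, with $f$ of full Galois group.

The trace function of $\Aut_E$ is a cuspidal Hecke eigenfunction with the same eigenvalues as $f$, cf. \cite{FGV}. By
multiplicity one, it is a multiple of $f$.

Let $V$ be the pull-back of $\Aut_E$ to $B_X$. It is a lisse Weil sheaf of rank $N$ with maximal geometric monodromy. In
particular it is geometrically irreducible, so by \cite{Laf} it is pure of weight $0$ after a constant twist. Its trace
function $\tau$ is then a multiple of the pull-back of $f$. We have $|\tau|\leq N$, and $\tau^a\bar\tau^b$ is the trace
function of
$$V^{a,b}:=V^{\otimes a}\otimes(V^*)^{\otimes b}.$$

Geometrically, $V^{a,b}$ extends to a tame local system on $B_T$, as in Sect.~\ref{specialization}. So its compactly supported
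Betti numbers can be computed on $B_\eta$, cf. \cite[Sect.~9.3]{KS}. A finite triangulation of the compactification of $B_\eta$
bounds their sum by a constant times $N^{a+b}$. This constant is independent of $X$ and $E$.

The trace formula and \cite[Th\'eor\`eme 3.3.1]{De2} now give, for $a+b<N$,
\begin{equation} \label{moment}
\frac{1}{|B_X(\Fq)|}\sum_{x\in B_X(\Fq)}\tau(x)^a\,\overline{\tau(x)}{}^{\,b}
=\on{Tr}(\on{Frob},I^{a,b})+O(q^{-1/2}),
\end{equation}
where $I^{a,b}$ is the space of geometric invariants in $V^{a,b}$.

\medskip

Suppose that $n\geq 3$. The geometric monodromy group contains $SL_N$. Since $a+b<N$, there are no $SL_N$-invariants unless
$a=b$. For $a=b$ they have a basis given by the $a!$ permutations, each of which is fixed by all of $GL_N$. So the trace in
\eqref{moment} is $a!$ if $a=b$, and $0$ otherwise. These are the moments of the complex Gaussian.

Suppose that $n=2$. Then $\Mon(V)$ is $Sp_N$ or $SO_N$. The arithmetic monodromy normalizes this group, so it consists of
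similitudes. There are no invariants when $a+b<N$ is odd. For $a=b$, the invariants of $\Mon(V)$ have a basis given by the
$(2a-1)!!$ pairings, each of which is fixed by all similitudes. Since $f$ is real, these two cases account for all of its
moments, and we obtain those of the real Gaussian.

\medskip

By the Lang--Weil estimate, every fiber of $B_X(\Fq)\to U_X(\Fq)$ has $q^m(1+O(q^{-1/2}))$ points, where $m$ is the relative
dimension. For large $q$ these fibers are non-empty, and $\tau$ descends to a bounded function on $U_X(\Fq)$. So
\eqref{moment} remains valid with $U_X$ in place of $B_X$.

In particular, the mean of $|\tau|^2$ on $U_X(\Fq)$ is $1+O(q^{-1/2})$. Thus, for large $q$, the function $f$ is not identically
zero there. After scaling it as in the theorem, we have $f=c\,\tau$ with $|c|=1+O(q^{-1/2})$. The non-zero main terms computed
above have $a=b$, so they do not depend on the argument of $c$. The theorem follows. \qed

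\ssec{Proof of Corollary \ref{gaussian}}

Put $D=(n^2-1)(g-1)$. By Siegel's formula, the total mass of $\Bun^0_{PGL_n}(\Fq)$ is
$$q^D\,\zeta_X(2)\cdots\zeta_X(n)=q^D(1+O(q^{-1})).$$
The points of $U_X(\Fq)$ have mass $1$, and there are $q^D(1+O(q^{-1/2}))$ of them. So a random bundle lies in $U_X(\Fq)$ with
probability $1-O(q^{-1/2})$.

Choose $q_1(g)\geq q_0$ so large that this error, and the error in Theorem~\ref{waves}, are at most $1/g$. Since $N\to\infty$
with $g$, every moment of $f_j$ on $U_{X_j}({\mathbb F}_{q_j})$ converges to the corresponding moment of $\mu$. The Gaussian
measure is determined by its moments, so the corollary follows. \qed

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky,
{\it The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support},
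arXiv:2010.01906.

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, {\it Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[Be]{Be} M.~Berry, {\it Regular and irregular semiclassical wavefunctions}, J. Phys. A {\bf 10} (1977).

\bibitem[BM]{BM} S.~Bhattacharya and Y.~Matsubara, {\it Fundamental groups of complements of wobbly divisors in intersections
of two quadrics}, arXiv:2609.31421.

\bibitem[BEG]{BEG} A.~Braverman, P.~Etingof and D.~Gaitsgory, {\it Quantum integrable systems and differential Galois theory},
Transform. Groups {\bf 2} (1997).

\bibitem[De1]{De1} P.~Deligne, {\it Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$,
Lecture Notes in Math. {\bf 569} (1977).

\bibitem[De2]{De2} P.~Deligne, {\it La conjecture de Weil II}, Publ. Math. IHES {\bf 52} (1980).

\bibitem[DPS]{DPS} R.~Donagi, T.~Pantev and C.~Simpson, {\it Twistor Hecke eigensheaves in genus 2}, arXiv:2403.17045.

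\bibitem[FK]{FK} J.~F{\ae}rgeman and M.~Kj{\ae}rsgaard, {\it Local constancy of the Betti automorphic category over the moduli
of curves}, arXiv:2610.12384.

\bibitem[FR]{FR} J.~F{\ae}rgeman and S.~Raskin, {\it Non-vanishing of geometric Whittaker coefficients for reductive groups},
arXiv:2207.02955.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\it On the geometric Langlands conjecture},
J. Amer. Math. Soc. {\bf 15} (2002).

\bibitem[Ga]{Ga} D.~Gaitsgory, {\it On a vanishing conjecture appearing in the geometric Langlands correspondence},
Ann. of Math. {\bf 160} (2004).

\bibitem[GLC]{GLC} D.~Arinkin, D.~Beraldo, J.~Campbell, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin and
N.~Rozenblyum, {\it Proof of the geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670,
2409.09856.

\bibitem[GR1]{GR1} D.~Gaitsgory and S.~Raskin, {\it Proof of the geometric Langlands conjecture I: construction of the functor},
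arXiv:2405.03599.

\bibitem[GR2]{GR2} D.~Gaitsgory and S.~Raskin, {\it Geometric Langlands in positive characteristic from characteristic zero},
arXiv:2508.02237.

\bibitem[Go]{Go} W.~Goldman, {\it Invariant functions on Lie groups and Hamiltonian flows of surface group representations},
Invent. Math. {\bf 85} (1986).

\bibitem[GT]{GT} A.~S.~Golsefidy and N.~Tamam, {\it Closure of orbits of the pure mapping class groups in the character variety},
preprint.

\bibitem[HR]{HR} D.~Hejhal and B.~Rackner, {\it On the topography of Maass waveforms for $PSL(2,\ZZ)$},
Experiment. Math. {\bf 1} (1992).

\bibitem[Ka]{Ka} N.~Katz, {\it Exponential sums and differential equations}, Ann. of Math. Studies {\bf 124} (1990).

\bibitem[KS]{KS} N.~Katz and P.~Sarnak, {\it Random matrices, Frobenius eigenvalues, and monodromy},
AMS Colloquium Publ. {\bf 45} (1999).

\bibitem[Laf]{Laf} L.~Lafforgue, {\it Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. {\bf 147} (2002).

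\bibitem[LL]{LL} A.~Landesman and D.~Litt, {\it Canonical representations of surface groups}, Ann. of Math. {\bf 199} (2024).

\bibitem[La1]{La1} G.~Laumon, {\it Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions},
Duke Math. J. {\bf 54} (1987).

\bibitem[La2]{La2} G.~Laumon, {\it Transformation de Fourier homog\`ene}, Bull. Soc. Math. France {\bf 131} (2003).

\bibitem[Li]{Li} J.~Li, {\it The space of surface group representations}, Manuscripta Math. {\bf 78} (1993).

\bibitem[NT]{NT} D.~Nadler and J.~Taylor, {\it The Whittaker functional is a shifted microstalk}, arXiv:2206.09216.

\bibitem[PP]{PP} S.~Pal and C.~Pauly, {\it The wobbly divisors of the moduli space of rank-2 vector bundles},
Adv. Geom. {\bf 21} (2021).

\bibitem[PX]{PX} J.~Previte and E.~Xia, {\it Topological dynamics on moduli spaces II}, Trans. Amer. Math. Soc. {\bf 354} (2002).

\bibitem[SGA1]{SGA1} A.~Grothendieck, {\it Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224} (1971).

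\end{thebibliography}

\end{document}
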